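\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
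\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[Stable birational types of hypersurfaces]{On the stable birational types of low degree hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general hypersurface of degree $d\geq 5$ and dimension $N\geq 9$ in characteristic $\neq 2$ is neither stably birational to, nor a retract of, any variety with fewer moduli.
In particular, it is stably birational to only countably many smooth hypersurfaces of its degree and dimension, up to isomorphism.
The same holds for all very general Fano hypersurfaces of degree $d\geq 7$ and, in characteristic zero, for very general quartics of large dimension.
In these ranges, this strengthens the failure of stable rationality, retract rationality and $\A^1$-connectedness established in \cite{LS}, \cite{Hot} and \cite{BBPZ}.
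\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a proper variety over an algebraically closed field $k$.
A rational self-map of $X$ is a point of $X(k(X))$. Two such maps are $R$-equivalent if they can be joined by a chain of rational curves defined over $k(X)$.
We call $X$ an \emph{$R$-retract} of a variety $Y$ if there are rational maps
$$
f\colon X\dashrightarrow Y\quad\text{and}\quad g\colon Y\dashrightarrow X
$$
such that $g\circ f$ is defined and $R$-equivalent to the identity.

This notion covers several classical ones.
If $X$ is stably birational to $Y$, then it is an $R$-retract of $Y\times \PP^r$ for some $r$.
A retract rational variety is an $R$-retract of a projective space, and a smooth proper $\A^1$-connected variety is an $R$-retract of a point, see \cite{AM}.
The rationality problem is thus the first case of a broader question: how many moduli must $Y$ have if $X$ is an $R$-retract of $Y$?

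\subsection{Hypersurfaces}
Let $X\subset \PP^{N+1}_k$ be a hypersurface of degree $d$.
As in \cite{LS}, we call $X$ very general if it has an equation whose coefficients are algebraically independent over the prime field.
Smooth hypersurfaces of degree $d\geq 3$ depend on
$$
\mu(d,N):=\binom{N+1+d}{d}-(N+2)^2
$$
moduli.

Building on \cite{Kol95,Voi15,CTP,Tot,Sch19,NO,Moe}, Lange and Schreieder \cite[Theorem 1.1]{LS} proved that in characteristic $\neq 2$ a very general $X$ has no decomposition of the diagonal if $d\geq 4$ and $N\leq (d+1)2^{d-4}$.
Such an $X$ is therefore not stably rational, not retract rational and not $\A^1$-connected.
The bound on $N$ has recently been removed by Hotchkiss \cite{Hot} for $d\geq 5$ and by B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} for $d=4$; see \cite{LX} for quartics in characteristic $2$.

Much less is known about how the stable birational type of $X$ varies.
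By arguments of Shinder \cite{Shi} and Schreieder \cite{Sch-var}, the above results imply that it is not constant, so it depends on at least one modulus; see also \cite{NO}.
Voisin \cite{Voi26} studies the variation for Fano threefolds by means of intermediate Jacobians. She also treats fourfolds, assuming that there is no cohomological decomposition of the diagonal.

We show that the stable birational type depends on all $\mu(d,N)$ moduli.

\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $\neq 2$, and let $X\subset\PP^{N+1}_k$ be a very general hypersurface of degree $d$.
Assume one of the following:
\begin{enumerate}[(a)]
\item $d\geq 5$ and $N\geq 9$;
\item $d\geq 7$ and $N\geq 5$;
\item $d=4$, $N\geq 10^4$ and $k$ has characteristic zero.
\end{enumerate}
Let $Y$ be any variety over an algebraically closed subfield $k_0\subset k$.
If $X$ is an $R$-retract of $Y_k$, or if $X$ is stably birational to $Y_k$, then $X$ is projectively equivalent to a hypersurface defined over $k_0$.
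\end{theorem}

There is no upper bound on $N$, and no condition on the dimension or the singularities of $Y$.
In characteristic zero the theorem covers all but finitely many pairs $(d,N)$ in the Fano range $4\leq d\leq N+1$.
Taking for $Y$ a point or a projective space over the algebraic closure of the prime field, we recover that $X$ is neither $\A^1$-connected nor retract rational.

\begin{corollary}\label{cor:main}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}[(1)]
\item $X$ is neither stably birational to, nor an $R$-retract of, any variety that can be defined over a field of transcendence degree less than $\mu(d,N)$ over the prime field.
\item Up to isomorphism, only countably many smooth hypersurfaces of degree $d$ in $\PP^{N+1}_k$ are stably birational to $X$.
\end{enumerate}
\end{corollary}

The bound in (1) is optimal, because $X$ itself can be defined over a field of transcendence degree $\mu(d,N)$.
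Both statements are deduced from the following rigidity theorem.

\begin{theorem}\label{thm:rigid}
Let $X$ be as in Theorem \ref{thm:main}.
Let $\cY\to B$ be a family of smooth hypersurfaces of degree $d$ in $\PP^{N+1}_k$ over a smooth connected curve, with fibre $X$ over a point $b_0$.
Assume that there is a rational map $\cY\dashrightarrow X$ whose restriction to the fibre over $b_0$ is $R$-equivalent to the identity.
Then all but finitely many fibres are projectively equivalent to $X$.
\end{theorem}

\begin{remark}
One may hope that the countable set in Corollary \ref{cor:main}(2) consists of $X$ alone. We do not prove this.
Our method also says nothing about cubics, and we do not know the analogue of Theorem \ref{thm:main} for correspondences in place of rational maps.
\end{remark}

\subsection{Outline of the argument}
We degenerate $X$ to a hypersurface that is singular along a smooth subvariety $W$.
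After deformation to the normal cone, one component of the special fibre is a quadric bundle over $W$, with affine part $U$.
This way of producing quadric bundles is used in \cite{BBPZ}, where $W$ is a Segre variety. The importance of the quadric at infinity is familiar from \cite{Sch19,Hot}.
We instead take $W$ with very ample canonical bundle, and we replace unramified cohomology by specialization of $R$-equivalence, cf.\ \cite{Kol04,HS}.
The quadric at infinity has no point over $k(U)$. We deduce that the generic point of $U$ can neither move in the direction of $W$ nor leave $U$ (Section \ref{sec:bundles}).

Next we place $U$ in a family of dimension at least $\mu(d,N)$ whose general member is a smooth hypersurface.
For $d\geq 5$ this is a matrix version of Mori's degeneration \cite{Mori}, which was used in \cite{Kol95}.
A counterexample to Theorem \ref{thm:rigid} specializes to a non-constant deformation $U_s$ of $U$ inside this family, together with rational maps $U_s\dashrightarrow U$ (Section \ref{sec:degeneration}).

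Two obstructions rule this out (Section \ref{sec:obstructions}).
The holomorphic forms on $W$ force the fibration $U\to W$ to deform along with $U$.
The Cassels--Pfister theorem then forces its discriminant to stay fixed to leading order, and the discriminant determines the quadric bundle infinitesimally.
Suitable subvarieties $W$ are constructed in Section \ref{sec:examples}.

\section{Preliminaries}

\subsection{Conventions}
All fields have characteristic $\neq 2$, and $k$ is algebraically closed.
Varieties are integral.
We write $\PP:=\PP^{N+1}_k$ and denote by $S_e$ the space of forms of degree $e$ on $\PP$.
For a vector bundle $\cN$, we write $\Tot(\cN)$ for its total space and $\PP(\cN)$ for its bundle of lines.
A collection of polynomials is very general if all their coefficients together are algebraically independent over the prime field.

\subsection{Specialization of $R$-equivalence}
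For a proper scheme $X$ over a field $L$, we use the equivalence relation on $X(L)$ generated by $\varphi(0)\sim\varphi(\infty)$ for $L$-morphisms $\varphi\colon\PP^1_L\to X$.
The following lemma is well known, cf.\ \cite{Kol04}.

\begin{lemma}\label{lem:R}
Let $A$ be a regular local ring, essentially of finite type over a field, with fraction field $L$ and residue field $\kappa$.
Let $\cX$ be a projective $A$-scheme.
\begin{enumerate}[(1)]
\item Let $\dim A=2$, with regular parameters $z_1,z_2$, and let $y\in\cX(L)$.
Let $y_i\in\cX(\kappa)$ be obtained by specializing $y$ first to the generic point of $\{z_i=0\}$ and then to the closed point.
Then $y_1$ and $y_2$ are $R$-equivalent.
\item If $\dim A=1$, then $R$-equivalent points of $\cX(L)$ specialize to $R$-equivalent points of $\cX(\kappa)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $y$ becomes a morphism after finitely many blow-ups of closed points.
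After the first blow-up, the strict transforms of the two curves are joined by a chain of copies of $\PP^1_\kappa$ with $\kappa$-rational intersection points.
This remains true at each later stage: blowing up one of the intersection points inserts another $\PP^1_\kappa$, and any other blow-up leaves the chain unchanged.
The two ends of the chain map to $y_1$ and $y_2$.
For (2), apply (1) to the local rings of $\PP^1_A$ at the points $0$ and $\infty$ of $\PP^1_\kappa$.
\end{proof}

\subsection{Quadratic forms}
An anisotropic form stays anisotropic over purely transcendental extensions and, by Springer's theorem \cite[VII.2.7]{Lam}, over extensions of odd degree.
An anisotropic form over the function field of a $k$-variety stays anisotropic after any extension of $k$, as one sees by specializing an isotropic vector at a $k$-point.
A diagonal form over $k(z_1,\dots,z_r)$ is anisotropic if its entries are monomials in distinct square classes, by comparison of leading terms.

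We also use the subform theorem of Cassels and Pfister \cite[IX.2.8]{Lam}.
Let $q,q'$ be non-degenerate forms over a field $\kappa$, with $q$ anisotropic and $q'$ of rank $r$.
If $q$ represents $q'(u_1,\dots,u_r)$ over $\kappa(u_1,\dots,u_r)$, then $q'$ is a subform of $q$.

\begin{lemma}\label{lem:aniso}
\begin{enumerate}[(1)]
\item If a quadratic form over a regular local ring is anisotropic over the residue field, then it is anisotropic over the fraction field.
\item Let $M$ be a $k$-variety of positive dimension, let $\cD\to M$ be smooth with geometrically integral generic fibre, and let $q$ be a quadratic form on a vector bundle on $\cD$ with values in a line bundle.
Assume that $q$ is anisotropic at some point $z\in \cD$ above a closed point of $M$.
Then $q$ is anisotropic over the function field of the geometric generic fibre.
\end{enumerate}
\end{lemma}
\begin{proof}
The order valuation of a regular local ring has a residue field that is purely transcendental over that of the ring.
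Reducing a primitive isotropic vector proves (1).

For (2), let $K'/k(M)$ be finite. Choose a discrete valuation ring $O$ with fraction field $K'$ that is centred at the image of $z$.
Then $\cD_O$ is regular and integral.
It has a point whose residue field arises from that of $z$ by an extension of $k$, and we apply (1) at this point.
\end{proof}

\section{Quadric bundles in the special fibre}\label{sec:bundles}

Fix $d\geq 4$.
Let $W\subset\PP$ be a smooth subvariety of dimension $w\geq 2$ and codimension $c\geq 2$, with ideal sheaf $\cI$ and normal bundle $\cN$.
Put $V:=\cN\oplus\cO_W$.
For $j=0,1,2$ choose
$$
F_j\in H^0(\PP,\cI^j(d)),\quad\text{with image}\quad P_j\in H^0(W,(\Sym^j\cN^\vee)(d)).
$$
We regard $P:=P_0+P_1+P_2$ as a section of $\cO(d)$ on $\Tot(\cN)$.
Homogenization identifies polynomials of degree $\leq 2$ on $\cN$ with quadratic forms on $V$. Let $q$ be the form that corresponds to $P$.
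We set
$$
U:=\{P=0\}\subset\Tot(\cN),\qquad E:=\{q=0\}\subset\PP(V),\qquad \Delta:=\{\det q=0\}\subset W.
$$
Let $\pi\colon E\to W$ be the projection, and let $U^\circ\subset U$ be the locus where $\pi$ is smooth.

\begin{definition}\label{def:admissible}
The quadruple $(W,F_0,F_1,F_2)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] The canonical bundle $\omega_W$ is very ample.
\item[(A2)] The map $S_1\to H^0(W,\cO(1))$ is bijective, $H^1(W,(\Lambda^2V)(-d))=0$, and
$$
H^i(W,(\Sym^j\cN^\vee)(e))=0\quad\text{if}\quad
\begin{cases}
i=0,\ j\geq 1,\ e\leq 1,\text{ or}\\
i=1,\ j\geq 0,\ e\leq 0,\text{ or}\\
i=2,\ j\geq 0,\ e<0.
\end{cases}
$$
\item[(A3)] The scheme $\Delta$ is an integral divisor. The locus where $q$ has corank $\geq 2$ has codimension $\geq 3$ in $W$, and $U\setminus U^\circ$ has codimension $\geq 2$ in $U$.
\item[(A4)] The form $P_2$ is anisotropic over $k(\Delta)$.
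\end{enumerate}
\end{definition}

We fix an admissible quadruple until the end of Section \ref{sec:degeneration}.
Wherever $P_2$ vanishes identically, $q$ is degenerate.
By (A3) and (A4), $P_2$ therefore vanishes along no divisor of $W$.
Since the generic fibre of $\pi$ is a smooth quadric of positive dimension, it follows that $U$ is integral.

By (A4), we can complete the square over the discrete valuation ring $\cO_{W,\Delta}$.
In suitable affine coordinates $v=(v_1,\dots,v_c)$ we get
\begin{equation}\label{eq:node}
P=P_2(v)-\delta,
\end{equation}
where $\delta$ is a uniformizer, because $\Delta$ is reduced.

\begin{lemma}\label{lem:infinity}
The form $q$ is anisotropic over $k(W)$, and $P_2$ is anisotropic over $k(U)$.
\end{lemma}
\begin{proof}
By (A4), the value of $P_2$ on a nonzero vector over $k(W)$ is nonzero and has even valuation along $\Delta$.
Together with \eqref{eq:node}, this proves the first claim.
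The local ring of $U$ at the point $\delta=v_1=\dots=v_c=0$ is regular with residue field $k(\Delta)$, so Lemma \ref{lem:aniso}(1) gives the second claim.
\end{proof}

Let $t$ be the coordinate on $\A^1$, and put
\begin{equation}\label{eq:Ft}
F^t:=F_0+t^{-1}F_1+t^{-2}F_2.
\end{equation}
The blow-up of $\PP\times\A^1$ along $W\times\{0\}$ has special fibre $\operatorname{Bl}_W\PP\cup\PP(V)$.
Removing $\operatorname{Bl}_W\PP$ gives the deformation to the normal cone of $W$. On it, $F^t$ is a regular section of $\cO(d)$ that restricts to $P$ at $t=0$.

Let $\cX\to\A^1$ be the closure of $\{F^t=0\}$ in the blow-up.
Since $t^2F^t$ lies in $(\cI,t)^2$ and has leading form $q$, the special fibre $\cX_0$ contains $E$ as a closed subset and $U$ as an open subset.
We call a point of $\cX_0(k(U))$ \emph{vertical} if it lies on $E$ and its image in $W(k(U))$ is the point given by $\pi\colon U\to W$.
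The generic point of $U$ is vertical.

\begin{lemma}\label{lem:vertical}
Let $C$ be a smooth projective connected curve over $k$, and let $\varphi\colon C_{k(U)}\to\cX_0$ be a $k$-morphism.
If $\varphi(b)$ is vertical for one point $b\in C(k)$, then it is vertical for all of them.
In particular, any point that is $R$-equivalent to a vertical point is vertical.
\end{lemma}
\begin{proof}
Write $L=k(U)$.
By Lemma \ref{lem:infinity}, vertical points lie in the open subset $U$.
Hence $\varphi$ factors through $E$, and we put $\psi:=\pi\circ\varphi$.

For $\omega\in H^0(W,\omega_W)$, consider the image of $\psi^*\omega$ in
$$
H^0(C_L,\Omega^w_{C_L/C})=H^0(C_L,\cO)\otimes_L\Omega^w_{L/k}=\Omega^w_{L/k}.
$$
It equals $\psi(b')^*\omega$ for every $b'\in C(k)$. Taking $b'=b$ shows that it equals $\pi^*\omega$.
As $\pi$ is generically smooth, $\pi^*\omega\neq 0$ for $\omega\neq 0$.
Taking ratios, we see that $\psi(b')$ and $\pi$ have the same image under the canonical embedding of $W$, so they coincide.

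The last claim is the case $C=\PP^1$.
\end{proof}

\section{Two obstructions}\label{sec:obstructions}

In this section, $(C,b)$ is a smooth pointed curve over $k$ with local parameter $s$.

\subsection{The fibration deforms}

\begin{proposition}\label{prop:base}
Let $\cU$ be a variety that is smooth over $C$ with fibre $U^\circ$ over $b$, and let $\widehat\cU$ be its formal completion along this fibre.
Let $x\colon\cU\to\PP$ be a morphism and $\rho\colon\cU\dashrightarrow W$ a rational map, both restricting to $\pi$ on $U^\circ$.
Then $\rho$ is regular along $U^\circ$, and there is $\gamma\in\GL_{N+2}(k[[s]])$ with $\gamma\equiv 1\bmod s$ such that $\rho=\gamma\circ x$ on $\widehat\cU$.
\end{proposition}
\begin{proof}
The map $\rho$ is defined in codimension one, so $\rho^*\omega$ is a regular form on $\cU$ for every $\omega\in H^0(W,\omega_W)$.
Given $u\in U^\circ$, choose $\omega_0$ that does not vanish at $\pi(u)$.
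Since $\pi$ is smooth at $u$, the form $\rho^*\omega_0$ does not vanish at $u$.
The identity $\rho^*\omega=\rho^*(\omega/\omega_0)\cdot\rho^*\omega_0$ shows that all functions $\rho^*(\omega/\omega_0)$ are regular at $u$.
By (A1), so is $\rho$.

We have $H^i(\Tot(\cN),\cO(e))=\bigoplus_jH^i(W,(\Sym^j\cN^\vee)(e))$.
Hence (A2) and the sequence $0\to\cO(-d)\to\cO\to\cO_U\to 0$ on $\Tot(\cN)$ give
$$
H^0(U,\cO(1))=S_1\quad\text{and}\quad H^1(U,\cO)=0.
$$
By the Euler sequence, every section of $\pi^*T_\PP$ on $U$ comes from a vector field on $\PP$.
The same holds on $U^\circ$, by (A3) and because $U$ is Cohen--Macaulay.

Suppose that $\rho$ and $\gamma\circ x$ agree modulo $s^j$ for some $j\geq 1$.
Modulo $s^{j+1}$ they then differ by a section of $\pi^*T_\PP$ on $U^\circ$, which can be removed by changing the coefficient of $s^j$ in $\gamma$.
Induction on $j$ concludes the proof.
\end{proof}

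\subsection{The quadratic form does not deform}
Viewing $q$ as a symmetric map $V\to V^\vee(d)$, we consider
$$
\theta\colon\End(V)\longrightarrow H^0(W,(\Sym^2V^\vee)(d)),\qquad \alpha\longmapsto q\alpha+\alpha^{\vee}q,
$$
where $\End(V)$ denotes the space of global endomorphisms.

\begin{lemma}\label{lem:torelli}
Let $Q\in H^0(W,(\Sym^2V^\vee)(d))$ be a quadratic form that vanishes on the kernel of $q$ at the generic point of $\Delta$.
Then $Q\in\im\theta$.
\end{lemma}
\begin{proof}
Let $W'\subset W$ be the open subset where $q$ has corank $\leq 1$.
On $W'$ there is an exact sequence (cf.\ \cite{Joz})
$$
0\longrightarrow(\Lambda^2V)(-d)\xrightarrow{\ \beta\mapsto\beta q\ }V\otimes V^\vee\xrightarrow{\ \theta\ }(\Sym^2V^\vee)(d),
$$
and $Q$ is a section of the image of the last map.
To see this, write locally $q=\operatorname{diag}(u_1,\dots,u_{c+1})$, where $u_1,\dots,u_c$ are units and $u_{c+1}$ is an equation of $\Delta$.
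Then $\theta(\alpha)_{ij}=u_i\alpha_{ij}+u_j\alpha_{ji}$.
This gives the stated kernel. It also shows that the image consists of the symmetric matrices whose last diagonal entry vanishes on $\Delta$.

By (A3), the groups $H^0$ and $H^1$ of a vector bundle are the same on $W$ and on $W'$.
The lemma thus follows from $H^1(W,(\Lambda^2V)(-d))=0$.
\end{proof}

\begin{proposition}\label{prop:fibre}
Let
$$
P^s\in\bigoplus_{j\leq 3}H^0(W,(\Sym^j\cN^\vee)(d))\otimes_k\cO_{C,b}
$$
satisfy $P^s\equiv P+s^iQ\bmod s^{i+1}$, where $i\geq 1$ and $Q$ does not depend on $s$.
Put $K:=k(W\times C)$.
Assume that $q$ is isotropic over the function field of an irreducible component of $\{P^s=0\}\subset\A^c_K$.
Then $Q$ has degree $\leq 2$ and lies in $\im\theta$.
\end{proposition}
\begin{proof}
After passing to a double cover of $C$ that is ramified at $b$, we may assume that $i$ is even.

\textbf{Step 1.} The polynomial $P^s$ is irreducible over $K$.

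Suppose not. By Gauss' lemma, $P^s=P'P''$ with non-constant polynomials over the local ring of $W\times C$ along $W\times\{b\}$.
Since $P$ is irreducible of degree two, we may assume that $P'\equiv P$ and $P''\equiv 1\bmod s$.
Then $\deg P'=2$ and $\deg P''=1$.
The lowest nonzero coefficient in the $s$-adic expansion of the cubic part of $P^s$ is therefore $\lambda P_2$, where $\lambda$ is a nonzero rational section of $\cN^\vee$.
This coefficient is regular on $W$, and $P_2$ vanishes along no divisor.
Hence $\lambda$ is regular, which contradicts (A2).

\textbf{Step 2.} The polynomial $P^s$ has degree two.

By Step 1, $q$ has a nowhere vanishing isotropic vector on a dense open subset of $\{P^s=0\}$.
If $P^s$ had degree three, then intersecting with a general line would give a closed point of odd degree in this open subset.
By Springer's theorem, $q$ would be isotropic over $K$, and hence over $k(W)$. This contradicts Lemma \ref{lem:infinity}.

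\textbf{Step 3.} The form $Q$ vanishes on the kernel of $q$ over $\kappa:=k(\Delta)$.

Let $A$ be the local ring of $W\times C$ at the generic point of $\Delta\times\{b\}$. It has regular parameters $\delta$ and $s$.
In the coordinates \eqref{eq:node}, the linear part of $P^s$ is divisible by $s^i$.
Completing the square over $A$ thus gives
$$
P^s=P_2^s(v')-\delta+s^i\phi,\qquad P^s_2\equiv P_2,\quad \phi\equiv Q(0)\pmod s,
$$
where $v'$ is a translate of $v$ and $\phi\in A$.
We have to show that the residue $\bar\phi\in\kappa$ is zero. Suppose that it is not.

The local ring of $\{P^s=0\}$ at the point $s=\delta=v'=0$ is regular, with parameters $s,v'_1,\dots,v'_c$.
Consider the monomial valuation that gives weight $1$ to $s$ and weight $i/2$ to each $v'_j$.
Its residue field is the rational function field $\kappa(u_1,\dots,u_c)$, where $u_j$ is the residue of $v'_j/s^{i/2}$.
The equation $P^s=0$ shows that $\delta/s^i$ is a unit with residue $\bar P_2(u)+\bar\phi$.

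By assumption, $P_2\perp\langle-\delta/s^i\rangle\cong q$ is isotropic over the function field of $\{P^s=0\}$.
So its reduction is isotropic over $\kappa(u)$.
As $\bar P_2$ is anisotropic by (A4), it represents $\bar P_2(u)+\bar\phi$ over $\kappa(u)$.
After homogenization, the subform theorem shows that $\bar P_2\perp\langle\bar\phi\rangle$ is a subform of $\bar P_2$.
This is impossible, since the ranks are $c+1$ and $c$.

The proposition now follows from Lemma \ref{lem:torelli}.
\end{proof}

\section{The degeneration argument}\label{sec:degeneration}

The deformation to the normal cone has the single parameter $t$.
To account for all moduli of $X$, we need to let $W$ move and to allow one parameter for each independent endomorphism of $\cN$.

\begin{definition}\label{def:unfolding}
An \emph{unfolding} of the admissible quadruple consists of
\begin{itemize}
\item a smooth affine pointed variety $(H,0)$;
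\item a vector space $\TT$ with a nonzero vector $\tau$;
\item a separated morphism of finite type $\cA\to H\times\TT$ and a morphism $x\colon\cA\to\PP$;
\item a subspace $\Pi\subset\bigoplus_{j\leq 3}H^0(W,(\Sym^j\cN^\vee)(d))$,
\end{itemize}
subject to the following conditions.
\begin{enumerate}
\item[(B1)] $\dim H\geq h^0(\cN)-(N+2)^2+1$, $\dim\TT=\dim\End(\cN)$ and $\dim\Pi=\dim S_d$.
\item[(B2)] Over the line $t\mapsto(0,t\tau)$, the pair $(\cA,x)$ is the deformation to the normal cone of $W$, and $\cA\to H\times\TT$ is smooth at all points above this line.
For some open subset $\TT^\circ\supset k^*\tau$, the map $x$ identifies $\cA$ over $H\times\TT^\circ$ with $\PP\times H\times\TT^\circ$.
\item[(B3)] The section $F^t$ over this line extends to a section of $x^*\cO(d)$ on $\cA$. So does every element of $\Pi$, viewed as a section on the fibre $\Tot(\cN)$.
\item[(B4)] Let $(C,b)\to(H\times\TT,0)$ be a map from a smooth connected pointed curve. Let $\cU\subset\cA_C$ be a locally closed subvariety that is smooth over $C$ with fibre $U^\circ$ over $b$.
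If $\gamma\circ x$ maps $\widehat\cU$ into $W$ for some $\gamma\in\GL_{N+2}(k[[s]])$ with $\gamma\equiv 1 \bmod s$, then $C\to H\times\TT$ is constant.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $k$ be uncountable.
Assume that there is an admissible quadruple with an unfolding, such that the coefficients of $F^t$ are algebraically independent over the prime field.
Then the conclusion of Theorem \ref{thm:rigid} holds for very general hypersurfaces of degree $d$ and dimension $N$ over every algebraically closed field of the same characteristic as $k$.
\end{theorem}
\begin{proof}
Suppose that there is a counterexample $\cY\to B$.
By constructibility, only finitely many of its fibres are projectively equivalent to $X$.
The counterexample is defined over an algebraically closed field of finite transcendence degree. We can embed this field into $\Omega:=\overline{k(t)}$ in such a way that the equation of $X$ becomes $F^t$.
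We may thus work over $\Omega$ and assume that $X=\cX_\Omega$.
After shrinking $B$, the family is given by forms $\Phi_b$, $b\in B$, with $\Phi_{b_0}=F^t$.

\textbf{Step 1.} We construct a family of dimension at least $\mu(d,N)$ through $U^\circ$.

Let $\Lambda\subset\Pi$ be a complement of $\Pi\cap\im\theta$, and put $\cS:=H\times\TT\times\Lambda$.
Since $H^0(\cN^\vee)=0$, we have $\dim\End(V)=1+h^0(\cN)+\dim\End(\cN)$.
Hence (B1) gives
\begin{equation}\label{eq:dim}
\dim\cS\geq\dim S_d-(N+2)^2.
\end{equation}

By (B3), we can choose an extension $\tilde F$ of $F^t$ to $\cA$, and extensions $\tilde\lambda$ of the elements $\lambda\in\Lambda$ that depend linearly on $\lambda$.
In the subscheme $\{\tilde F+\tilde\lambda=0\}\subset\cA\times\Lambda$, take the locus that is smooth of relative dimension $N$ over $\cS$, and remove $U\setminus U^\circ$ from the fibre over $0$.
Call the result $\cU\to\cS$.

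The fibre of $\cU$ over $0$ is $U^\circ$.
Along the line $p(t):=(0,t\tau,0)$, the family $\cU$ is an open subset of $\cX$.
Over a dense open subset $\cS^\circ$ that contains the generic point of this line, $\cU$ is a family of smooth hypersurfaces $\{F_\sigma=0\}\subset\PP$, where $\sigma\in\cS^\circ$.

\textbf{Step 2.} We move the counterexample into $\cS^\circ_\Omega$.

By \eqref{eq:dim}, the scheme
$$
\{(\sigma,\gamma,b)\in\cS^\circ_\Omega\times\GL_{N+2}\times B\mid F_\sigma=\Phi_b\circ\gamma\}
$$
has positive dimension at the point $(p(t),1,b_0)$.
Choose an irreducible curve in it through this point.
If $\sigma$ were constant on the curve, then so would be $b$, because only finitely many fibres are projectively equivalent to $X$.
Then $\gamma$ would be constant too, as the stabilizer of $F^t$ is finite \cite{MM}.
So $\sigma$ is not constant.

We replace $B$ by the normalization of this curve.
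We now have a non-constant map $\sigma\colon B\to\cS^\circ_\Omega$ with $\sigma(b_0)=p(t)$. We also have a rational map
$$
g\colon\cU\times_\cS B\dashrightarrow X
$$
whose restriction to the fibre over $b_0$ is $R$-equivalent to the identity.

\textbf{Step 3.} We specialize $t\to 0$.

The smooth compactification $\bar B$ of $B$, the point $b_0$, the maps $\sigma$ and $g$, and the $R$-equivalence are all defined over a finite extension $K'$ of $k(t)$.
Let $D$ be the normalization of $\A^1$ in $K'$, and let $o\in D$ lie over $t=0$.
Fix a projective compactification $\bar\cS$ of $\cS$.
By resolution of surface singularities, $\bar B$ has a regular projective model $\cB\to D$ on which $\sigma$ extends to a morphism $\cB\to\bar\cS$.
Let $C_0\subset\cB$ be the section given by $b_0$.
We may assume that the union of $C_0$ and the reduced fibre over $o$ has simple normal crossings.

The fibre $\cB_o$ is connected. It is not contracted by $\sigma$, because $\sigma$ is non-constant on the generic fibre.
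The point $C_0\cap\cB_o$ maps to $0\in\cS$.
Take a shortest chain of components of $\cB_o$ from this point to a component that is not contracted.
This gives distinct curves $C_1,\dots,C_r$ and points $b_i\in C_{i-1}\cap C_i$ for $1\leq i\leq r$, such that $\sigma$ maps $C_1,\dots,C_{r-1}$ and all $b_i$ to $0$, while $\sigma|_{C_r}$ is non-constant.

Let $\cU_\cB$ be the pullback of $\cU$ to $\sigma^{-1}(\cS)$.
It is regular and integral, and $g$ is a rational map $\cU_\cB\dashrightarrow\cX$ over $\A^1$.
For $0\leq i\leq r$, let $\cU_i$ be the component of the preimage of $C_i$ that contains the fibres $U^\circ$ over those points $b_1,\dots,b_r$ that lie on $C_i$.
Since $\cX$ is proper over $\A^1$, we can restrict $g$ to the divisor $\cU_i$, and restrict the result $g_i$ further to such a fibre.
In this way we get points $g_{i-1}(b_i)$ and $g_i(b_i)$ of $\cX_0(k(U))$.

We claim that all these points are vertical.
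The map $g_0$ is $R$-equivalent to the identity over $K'$.
By Lemma \ref{lem:R}(2), $g_0(b_1)$ is thus $R$-equivalent to the generic point of $U$.
The points $g_{i-1}(b_i)$ and $g_i(b_i)$ are $R$-equivalent by Lemma \ref{lem:R}(1), applied to the local ring of $\cU_\cB$ at the generic point of the fibre over $b_i$.
For $0<i<r$ we have $\cU_i=C_i\times U^\circ$. So $g_i$ defines a morphism $(C_i)_{k(U)}\to\cX_0$ that joins $g_i(b_i)$ to $g_i(b_{i+1})$.
The claim now follows from Lemma \ref{lem:vertical}.

\textbf{Step 4.} We derive a contradiction.

Let $C$ be a small neighbourhood of $b_r$ in $C_r$.
Since $g_r(b_r)$ is vertical, it lies in the open subset $U\subset\cX_0$.
Hence $g_r$ is a rational map $\cU_r\dashrightarrow U$, and $\rho:=\pi\circ g_r$ restricts to $\pi$ on the fibre over $b_r$.
By Proposition \ref{prop:base}, $\rho=\gamma\circ x$ on the formal completion. By (B4), the map $C\to H\times\TT$ is therefore constant.

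It follows that, over $C$, the variety $\cU_r$ is open in $\{P+\lambda(s)=0\}\subset\Tot(\cN)\times C$, where $\lambda\colon C\to\Lambda$ is non-constant and vanishes at $b_r$.
Moreover, $x$ is the projection to $W$, so $\gamma$ preserves $W$.
The automorphism group of $W$ is finite by (A1), and $\gamma\equiv 1 \bmod s$.
Thus $\gamma$ acts trivially on $W$, and $\rho=x$.

This means that $g_r$ is a map over $W$, so $q$ is isotropic over the function field of $\cU_r$.
By Proposition \ref{prop:fibre}, the lowest nonzero coefficient of $\lambda(s)$ lies in $\im\theta$.
This contradicts the choice of $\Lambda$.
\end{proof}

\section{Construction of admissible quadruples}\label{sec:examples}

In this section $k$ is uncountable.

\begin{lemma}\label{lem:bertini}
Let $W\subset\PP$ be smooth with $w,c\geq 2$.
Assume that, for $j=1,2$, the section $P_j$ is a general member of a linear space of sections that generates $(\Sym^j\cN^\vee)(d)$, and that $F_0\in S_d$ is general.
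Then (A3) holds.
\end{lemma}
\begin{proof}
The sections in question generate $(\Sym^2V^\vee)(d)$.
In a fibre of this bundle, corank $\geq 2$ is a condition of codimension three, and $\det q=\det P_2=0$ has codimension two. Containing a given nonzero vector in the kernel has codimension $c+1$.
A dimension count gives both codimension estimates in (A3).
It also shows that $\det P_2$ vanishes on no component of $\Delta$.

On $\{\det P_2\neq 0\}$, completing the square shows that $\Delta$ is given by $F_0=\Theta$, where $\Theta$ is a section of $\cO(d)$ that depends only on $P_1$ and $P_2$.
This is a general member of the very ample system spanned by $S_d$ and $\Theta$.
It is integral by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}.
\end{proof}

\subsection{Complete intersections}

\begin{proposition}\label{prop:ci}
Let $d\geq 5$ and $a:=\lfloor(d-1)/2\rfloor$.
Assume that there is an integer $c$ with
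$$
2\leq c\leq N-2,\qquad ac\geq N+3,\qquad c\leq 2^{N-c}.
$$
Then the hypotheses of Theorem \ref{thm:criterion} are satisfied.
\end{proposition}
\begin{proof}
Choose very general forms $G_i\in S_a$, $\ell_{ij}\in S_{d-2a}$, $\ell_i\in S_{d-a}$ and $F_0\in S_d$, where $1\leq i\leq j\leq c$.
Put
$$
W:=\{G_1=\dots=G_c=0\},\qquad F_1:=\sum\ell_iG_i,\qquad F_2:=\sum\ell_{ij}G_iG_j.
$$
Then $\cN=\cO_W(a)^{\oplus c}$ and
\begin{equation}\label{eq:P}
P=F_0+\sum\ell_iv_i+\sum\ell_{ij}v_iv_j.
\end{equation}
The summand $F_0$ ensures that the coefficients of $F^t$ are algebraically independent.

\textbf{Step 1.} The quadruple is admissible.

We have $\omega_W=\cO(ac-N-2)$, which gives (A1).
Condition (A2) holds because $a\geq 2$ and $W$ is a complete intersection of dimension $w\geq 3$.
Lemma \ref{lem:bertini} gives (A3).

For (A4), we apply Lemma \ref{lem:aniso}(2) over the algebraic closure of the prime field. We take for $M$ the space of all coefficients, and for $\cD$ the locus in $\{G=\det q=0\}\subset \PP\times M$ that is smooth over $M$.
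It thus suffices to find special coefficients and a point at which these $c+1$ equations are transversal and $P_2$ is anisotropic.

Put $r:=N-c$.
List the square-free monomials in $z_1,\dots,z_r$ by increasing degree as $m_0=1$, $m_1=z_1,\dots,m_r=z_r$, $m_{r+1},\dots$, and put $m_i:=0$ for $i\geq 2^r$.
For $r<i\leq N+1$, we define a quadric $e_i$ as follows.
If $m_i=0$, let $e_i:=x_0x_i$.
Otherwise write $m_i=m_jm_l$ with $j,l<i$, and let $e_i:=x_0x_i-x_jx_l$.
We specialize to
$$
G_i=x_0^{a-2}e_{r+i},\qquad F_0=x_0^{d-2}e_{N+1},\qquad P_1=0,\qquad P_2=x_0^{d-2a-1}\sum_{i=1}^cx_{i-1}v_i^2.
$$
In the chart $x_0=1$, the equations $G=F_0=0$ transversally cut out the graph $x_i=m_i(z)$.
At its generic point, $P_2=\langle m_0,\dots,m_{c-1}\rangle$ is anisotropic because $c\leq 2^r$, and $\det q$ is a unit times $F_0$.
This proves (A4).

\textbf{Step 2.} The quadruple has an unfolding.

The orbit of $G=(G_1,\dots,G_c)\in S_a^{\oplus c}$ under $\GL_{N+2}\times\GL_c$ has dimension at most $(N+2)^2+c^2-1$.
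Take an affine subspace through $G$ that is complementary to the tangent space of the orbit.
Let $H$ be an affine neighbourhood of $G$ in this subspace that meets the orbit only in its base point $G$.
Let $\TT$ be the space of $c\times c$ matrices, $\tau$ the identity matrix and $\TT^\circ=\GL_c$.
We put
$$
\cA:=\{(x,v,G',T)\in\Tot(\cO_\PP(a)^{\oplus c})\times H\times\TT\mid G'(x)=Tv\}.
$$
Finally, let $\Pi:=\bigoplus_jH^0(W,(\Sym^j\cN^\vee)(d))$. Only $j\leq 3$ contributes, as $d<4a$.

Since $G$ is a regular sequence, $\Pi$ is the degree $d$ part of the associated graded ring of $k[x_0,\dots,x_{N+1}]$ for the ideal $(G)$. So $\dim\Pi=\dim S_d$.
Together with $h^0(\cN)=c(\dim S_a-c)$, this gives (B1).
Condition (B2) is clear from the equations.
Condition (B3) holds because \eqref{eq:P} and the elements of $\Pi$ are given by polynomials in $x$ and $v$.

In the situation of (B4), let $(G^s,T^s)$ be the given curve.
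Choose a complement $S'$ of $\langle G_1,\dots,G_c\rangle$ in $S_a$, and write
$$
G^s=\beta\cdot(G\circ\gamma)+G'',\qquad \beta\in\GL_c(k[[s]]),\quad G''\in S'[[s]]^{\oplus c}.
$$
By assumption, $G\circ\gamma$ vanishes on $\widehat\cU$, and so $G''(x)=T^sv$ there.

Suppose that $(G'',T^s)\neq 0$. Its lowest nonzero coefficient $(\dot G,\dot T)$ satisfies $\dot G(x)=\dot Tv$ on $U^\circ$.
The generic fibre of $U\to W$ lies in no affine hyperplane, so $\dot T=0$ and $\dot G|_W=0$.
As the entries of $\dot G$ lie in $S'$, this forces $\dot G=0$, a contradiction.
Hence $T^s=0$ and $G^s$ lies in the orbit of $G$.
By the choice of $H$, we get $G^s=G$.
\end{proof}

\subsection{Linear sections of Segre varieties}
For $d=4$ and an intersection of quadrics $W$, the form $P_2$ would have constant coefficients, and (A4) would fail.
We use a determinantal variety instead.
The products of two minors with suitable weights in Step 2 below are modelled on \cite[Section 4]{BBPZ}.

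\begin{proposition}\label{prop:segre}
Let $d=4$, and let $k$ have characteristic zero.
Assume that $N+1=nm+w$, where
$$
6\leq w\leq n-2\quad\text{and}\quad n\leq m\leq 1+\binom{r+1}{2}\quad\text{for}\quad r:=\left\lfloor\frac{w-1}{2}\right\rfloor.
$$
Then the hypotheses of Theorem \ref{thm:criterion} are satisfied.
\end{proposition}
\begin{proof}
Let $\Sigma=\PP^n\times\PP^m$ be the locus of rank one in the projective space of $(n+1)\times(m+1)$ matrices.
Embed $\PP$ into this space by a very general linear map. Its codimension is $l:=n+m-w$.
Then $W:=\Sigma\cap\PP$ is smooth of dimension $w$, and $\cN$ is the restriction of $T_{\PP^n}\boxtimes T_{\PP^m}$.

Let $F_2$ be a quadratic form in the $2\times 2$ minors, let $F_1$ be a linear combination of these minors with quadrics as coefficients, and let $F_0\in S_4$. We choose all of them very general, jointly with the embedding.
As before, the coefficients of $F^t$ are algebraically independent.
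Condition (A1) holds because $\omega_W=\cO(m-w-1,n-w-1)$.
The minors generate $\cN^\vee(2)$, so Lemma \ref{lem:bertini} gives (A3).

\textbf{Step 1.} Condition (A2) holds.

Suppose that $e,e'<0$ or that $|e-e'|\leq 1$.
Then the terms of the Koszul resolution of $\cO_W(e,e')$ on $\Sigma$ have cohomology only in degrees $0$ and $n+m$.
Hence
\begin{equation}\label{eq:line}
H^i(W,\cO(e,e'))=0\quad\text{for }0<i<w,
\end{equation}
and $H^0(W,\cO(e,e'))$ consists of the forms of bidegree $(e,e')$ modulo the equations of $W$.
In particular, $H^0(W,\cO(1))=S_1$.

The Euler sequences give a resolution
\begin{equation}\label{eq:res}
0\to\cO\to\cO(1,0)^{n+1}\oplus\cO(0,1)^{m+1}\to\cO(1,1)^{(n+1)(m+1)}\to\cN\to 0.
\end{equation}
So $\cN(-4)$ and $\cN^{\otimes 2}(-4)$ have left resolutions of length $\leq 4$ by sums of bundles $\cO(e,e')$ with $e,e'<0$.
As $w\geq 6$, we get $H^1((\Lambda^2V)(-4))=0$.

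For $j=0$, the remaining vanishings in (A2) follow from \eqref{eq:line}.
For $j\geq 1$, the bundle $\Sym^j\cN^\vee$ is a direct summand of $(\cN^\vee)^{\otimes j}$.
By \eqref{eq:res}, the latter has a right resolution $R^0\to R^1\to\cdots$ by sums of bundles $\cO(e,e')$ with $e,e'\leq 0$.
Here $R^0$ is a sum of copies of $\cO(-j,-j)$, and $R^1$ is a sum of copies of $\cO(-j,1-j)$ and $\cO(1-j,-j)$.

Consequently, negative twists of $(\cN^\vee)^{\otimes j}$ have no cohomology in degrees $<w$.
The vanishing $H^0(R^0)=H^1(R^0)=H^0(R^1)=0$ deals with the untwisted bundle.
For $j\geq 2$ we have $H^0(R^0(1))=0$.
For $j=1$, the map $H^0(R^0(1))\to H^0(R^1(1))$ is injective, because no linear form on $\PP^n$ vanishes on $W$.
This proves (A2).

\textbf{Step 2.} Condition (A4) holds.

As in Proposition \ref{prop:ci}, it suffices by Lemma \ref{lem:aniso}(2) to treat one special choice of the data.
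We use coordinates $x_i,y_j$ on $\Sigma$ and work in the chart $x_0=y_0=1$.
Put $r':=w-1-r\geq r$.
The $l+1$ linear forms $x_iy_0$ with $i>r$ and $x_0y_j$ with $j>r'$ transversally cut out $\A^r\times\A^{r'}$.
We use $l$ of them to define $\PP$, let $F_0$ be the last one times $(x_0y_0)^3$, and put $F_1=0$.
It remains to choose $F_2$ such that $P_2$ is anisotropic at the generic point of $\A^r\times\A^{r'}$.

Let $(a_1,b_1):=(0,0)$, and let $(a_2,b_2),(a_3,b_3),\dots$ run through the pairs $0\leq a<b$ in order of increasing $b$.
Then $a_i,b_i<i$, and $a_i,b_i\leq r$ for $i\leq m$.
Let $[a,i;b,j]$ denote the minor with rows $a,i$ and columns $b,j$.
For a parameter $\varepsilon\neq 0$, we put
$$
F_2:=\sum_{i=1}^n\sum_{j=1}^m\varepsilon^{2(i+j)}\,[a_i,i;a_j,j]\,[b_i,i;b_j,j].
$$

The minors $v_{ij}:=[0,i;0,j]$ with $i,j\geq 1$ give coordinates on the normal bundle. We set $v_{0j}=v_{i0}=0$.
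Modulo the square of the ideal of $\Sigma$, we have
$$
[a,i;b,j]=x_ay_bv_{ij}+x_iy_jv_{ab}-x_ay_jv_{ib}-x_iy_bv_{aj}.
$$
In the coordinates $u_{ij}:=\varepsilon^{i+j}v_{ij}$, the form $P_2$ is therefore polynomial in $\varepsilon$. At $\varepsilon=0$ it becomes
$$
\sum_{i,j}x_{a_i}x_{b_i}y_{a_j}y_{b_j}u_{ij}^2.
$$
Its coefficients are distinct square-free monomials in $x_1,\dots,x_r,y_1,\dots,y_r$, so it is anisotropic.
By Lemma \ref{lem:aniso}(2), $P_2$ is anisotropic for transcendental $\varepsilon$.

\textbf{Step 3.} We have $\End(\cN)=k$.

Write $\mathcal E_n:=T_{\PP^n}\otimes\Omega_{\PP^n}$.
Since $T_{\PP^n}$ is simple, $H^0(\mathcal E_n)=k$ and $H^0(\mathcal E_n(-1))=0$.
For $j\geq 2$, the sequence
$$
0\to\Omega_{\PP^n}(-j)\to\Omega_{\PP^n}(1-j)^{n+1}\to\mathcal E_n(-j)\to 0
$$
shows that $\mathcal E_n(-j)$ has cohomology only in degrees $\geq n-1$.
As $l<n+m-2$, the K\"unneth formula gives
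$$
H^j(\Sigma,\mathcal E_n(-j)\boxtimes\mathcal E_m(-j))=0\quad\text{for }1\leq j\leq l.
$$
By the Koszul resolution, $k=H^0(\Sigma,\mathcal E_n\boxtimes\mathcal E_m)$ surjects onto $\End(\cN)$.

\textbf{Step 4.} The quadruple has an unfolding.

By \eqref{eq:line} and \eqref{eq:res}, the map $S_1^{(n+1)(m+1)}\to H^0(\cN)$ is surjective.
Up to sign, it is the differential of the map from the space of linear embeddings of $\PP$ to the Hilbert scheme of $\PP$.
So this Hilbert scheme is smooth of dimension $h^0(\cN)$ at $[W]$, and $[W]$ is a very general point of its component.
In particular, the numbers $h^0(\cI^j(4))$ for $j\leq 3$ are constant near $[W]$.

Let $H$ be a small smooth affine slice through $[W]$, complementary to the $\PGL_{N+2}$-orbit and meeting it only in $[W]$.
It carries a smooth family of subvarieties $W_h$.
Let $\TT=k$ and $\tau=1$, and let $\cA\to H\times\A^1$ be the deformation to the normal cone of this family.
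We put
$$
\Pi:=\bigoplus_{j\leq 3}H^0(\cI^j(4))/H^0(\cI^{j+1}(4)).
$$

The points of multiplicity four on a quartic form a linear space, and $W$ spans $\PP$. So $H^0(\cI^4(4))=0$ and $\dim\Pi=\dim S_4$.
With Step 3 this gives (B1), and (B2) is clear.
By Grauert's theorem, each $F\in H^0(\cI^j(4))$ extends to a family of quartics that vanish to order $j$ along $W_h$.
Dividing by $t^j$ gives a section on $\cA$, which proves (B3).

In the situation of (B4), let $(h(s),t(s))$ be the given curve.
Over $k((s))$, the map $x$ sends an $N$-dimensional component of the generic fibre of $\cU$ into $\gamma^{-1}W$, which has dimension $w<N$.
Since $x$ is injective on the fibres with $t\neq 0$, we get $t(s)=0$.
Then $x$ maps this component dominantly to $W_{h(s)}$, because $\pi$ is smooth on $U^\circ$.
Thus $W_{h(s)}=\gamma^{-1}W$, and $h(s)$ is constant by the choice of $H$.
\end{proof}

\section{Proof of the main results}

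\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Theorem \ref{thm:criterion}, it suffices to check the numerical conditions of Proposition \ref{prop:ci} or Proposition \ref{prop:segre}.

In case (a) we have $a\geq 2$, and we take $c=\lceil(N+3)/2\rceil$.
Then $N-c\geq 3$ and $c\leq(N-c)+4\leq 2^{N-c}$.

In case (b) we have $a\geq 3$, and we may assume that $N\leq 8$.
We take $c=3$ for $N=5,6$ and $c=4$ for $N=7,8$.

In case (c), let $uu'$ be the smallest number $\geq N+1$ with $u'\in\{u,u+1\}$.
Then $u\geq 100$ and $0\leq uu'-(N+1)<u$.
For $j\geq 0$, put $n=u-j$, $m=u'+j$ and
$$
w=N+1-nm=j(j+u'-u)-(uu'-N-1).
$$
Choose the smallest $j$ with $w\geq u/2$.
Then $j<1+\sqrt{3u/2}$ and $w<u/2+2j$.
Since $u\geq 100$, we have $3j+2\leq u/2$, and so $w\leq n-2$.
Moreover, $r=\lfloor(w-1)/2\rfloor\geq u/4-1$, which gives
$$
\binom{r+1}{2}\geq \frac{u(u-4)}{32}\geq 3u\geq m.\qedhere
$$
\end{proof}

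\begin{proof}[Proof of Theorem \ref{thm:main}]
After multiplying $Y$ by a projective space, we may assume that $X$ is an $R$-retract of $Y_k$, by means of maps $f$ and $g$.
Choose a finitely generated $k_0$-subalgebra $A\subset k$ such that $X$ spreads out to a family of smooth hypersurfaces $\cY\to M:=\Spec A$, and $f$ spreads out to a rational map $\tilde f\colon\cY\dashrightarrow Y$ over $k_0$.

The inclusion $A\subset k$ defines a $k$-point $b_0$ of the variety $M_k$, and the fibre of $\cY_k$ over $b_0$ is $X$.
The rational map $g\circ\tilde f_k\colon\cY_k\dashrightarrow X$ is defined at the generic point of this fibre, where it restricts to $g\circ f$.
So Theorem \ref{thm:rigid} applies to the normalization of every irreducible curve in $M_k$ through $b_0$.

It follows that the constructible set of points of $M_k$ whose fibre is projectively equivalent to $X$ is dense.
Since $k_0$ is algebraically closed, this set contains a point of $M(k_0)$.
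\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Smooth hypersurfaces of degree $d$ in $\PP^{N+1}$ have a coarse moduli space of dimension $\mu(d,N)$ over the algebraic closure of the prime field \cite{GIT}.
For such a hypersurface $X'$ over $k$, let $k_{X'}\subset k$ be the algebraic closure of the residue field of its moduli point.
Then $X'$ is projectively equivalent to a hypersurface over an algebraically closed subfield $k_0$ if and only if $k_{X'}\subset k_0$.

The transcendence degree of $k_{X'}$ is at most $\mu(d,N)$, and equality holds for $X'=X$.
So (1) follows from Theorem \ref{thm:main}.

If $X'$ is stably birational to $X$, then Theorem \ref{thm:main} gives $k_X\subset k_{X'}$. Comparing transcendence degrees, we find $k_X=k_{X'}$.
Thus $X'$ can be defined over the countable field $k_X$, which proves (2).
\end{proof}

\end{document}
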